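\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\fmod}{\operatorname{mod}}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\kxy}{k\langle x,y\rangle}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem{proposition}{Proposition}[section]
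\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Tame and wild artin algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 16G60. Secondary: 16G10, 16G70, 15A21}

\begin{abstract}
We prove the tame--wild dichotomy for arbitrary artin algebras, including finite rings and algebras over imperfect fields. Each artin algebra is generically tame or generically wild in the sense of Crawley-Boevey, and not both. In the wild case its modules encode pairs of matrices over the residue field up to simultaneous similarity. In the tame case almost all indecomposable modules of bounded endolength lie in finitely many one-parameter families and are fixed by the Auslander--Reiten translation.

The proof uses neither bocses nor a splitting of the radical. Its main step shows that almost all tubes met during a matrix reduction split off, unless one encounters the configuration of Jordan blocks which makes the invariant subspace problem wild.
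\end{abstract}
\maketitle

\section{Introduction and main results}

Kussin, Lenzing and Meltzer~\cite{KLM} traced the behaviour of the invariant subspace problem for operators with $T^n=0$ back to the Euler characteristic of a weighted projective line. There are finitely many indecomposables for $n\le5$, they come in families indexed by a curve for $n=6$, and the problem is wild for $n\geq7$; see also~\cite{RS08}. Over an algebraically closed field this pattern is an instance of Drozd's theorem~\cite{Dr,CB88}: a finite dimensional algebra is either tame or wild. The problem originally posed by Birkhoff~\cite{Bi}, however, concerns subgroups of finite abelian groups. It lives over $\ZZ/p^n$, where there is no ground field and Drozd's theorem does not apply. Such problems have had to be treated individually; see~\cite{RS06}, the survey~\cite{Kv}, and Schlegel's recent work on Birkhoff's problem~\cite{Sch}. In this paper we show that the pattern holds for every artin algebra.

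Let $O$ be a commutative artinian local ring with maximal ideal $\fm$ and residue field $k$, and let $\La$ be an artin $O$-algebra. Every artin algebra is a finite product of algebras of this kind. The \emph{endolength} of a module is its length over its endomorphism ring. A module is \emph{generic} if it is indecomposable, of infinite length and of finite endolength. Following Crawley-Boevey~\cite{CB91,CB92}, one calls $\La$ \emph{generically tame} if it has only finitely many generic modules of each endolength, and \emph{generically wild} if the endomorphism ring of some generic module is not a PI ring.

We also need a notion of wildness in terms of matrices. A \emph{pair} is a free $O$-module $V$, of any rank, with two endomorphisms $x,y$. Then $\bar V=V/\fm V$ is a $\kxy$-module. Three homomorphisms $\varphi_0,\varphi_1,\varphi_2\colon Q^1\to Q^0$ between finitely generated projective $\La$-modules determine modules
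\[
T(V)=\Coker\bigl(1\otimes\varphi_0+x\otimes\varphi_1+y\otimes\varphi_2\colon V\otimes_OQ^1\to V\otimes_OQ^0\bigr).
\]
We call $\La$ \emph{wild} if, for some such homomorphisms and some finite dimensional division $k$-algebra $\Delta$, there are $O$-linear maps
\[
\rho\colon\Hom_\La(T(V),T(V'))\longrightarrow\Hom_{\kxy}(\bar V,\bar V')\otimes_k\Delta
\]
with the following property.
\begin{itemize}
\item[(W)] The maps $\rho$ respect composition and identities, their kernels form a nilpotent ideal, and their images contain $\Hom(\bar V,\bar V')\otimes1$.
\end{itemize}
For pairs of finite rank, (W) and the Krull--Schmidt theorem give
\[
T(V)\cong T(V')\iff\bar V\cong\bar V',
\]
and $T(V)$ is indecomposable if $\End(\bar V)/\rad=k$. If $O=k$ is algebraically closed, then $\Delta=k$ and $\La$ is wild in Drozd's sense.

\begin{ThmA}
The following conditions on an artin algebra $\La$ are equivalent.
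\begin{enumerate}
\item $\La$ is not generically tame.
\item $\La$ is generically wild.
\item $\La$ is wild.
\end{enumerate}
\end{ThmA}

The tame side is modelled on the \emph{tame bimodule algebras} $H=\left(\begin{smallmatrix}D&E\\0&D'\end{smallmatrix}\right)$. Here $D,D'$ are finite dimensional division $k$-algebras, $k$ acts centrally on $E$, and $\dim{}_DE\cdot\dim E_{D'}=4$. The algebra $H$ has a unique generic module $G$, and its tubes are indexed by the points of a noncommutative curve of genus zero~\cite{Ku}. A \emph{one-parameter family} of $\La$-modules is a full subcategory $\Ff$ of indecomposables of finite endolength, together with a full functor $\Ff\to\Mod H$ which has nilpotent kernel and preserves and reflects finite length. We require that its essential image consists of $G$ and the indecomposables from all but finitely many tubes. The members of $\Ff$ then correspond bijectively to these $H$-modules.

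\begin{ThmB}
Assume that $\La$ is not wild. For each $n$ there are finitely many one-parameter families which contain all generic modules of endolength at most $n$, and all but finitely many of the other indecomposables of endolength at most $n$. In particular, for a generic module $Z$ the division ring $\End(Z)/\rad$ is finite over its centre, which is a function field in one variable over $k$.
\end{ThmB}

\begin{ThmC}
Assume that $\La$ is not wild. For each $n$, all but finitely many indecomposable modules $Z$ of finite length and of endolength at most $n$ satisfy $\tau Z\cong Z$.
\end{ThmC}

Endolength is bounded by length over $O$, so both theorems apply to modules of bounded length. For finite rings, endolength is the measure which makes the assertions non-trivial.

Over an algebraically closed field these results are due to Drozd~\cite{Dr} and Crawley-Boevey~\cite{CB88,CB91}. Crawley-Boevey proposed the generic notions as a way of extending the dichotomy beyond this case~\cite{CB92}. Bautista, P\'erez and Salmer\'on~\cite{BPS} obtained parametrizations for generically tame algebras over infinite perfect fields, and Krause~\cite{Kr} studied generic modules over artin algebras by functorial methods. To our knowledge the dichotomy was open for finite rings and for algebras over imperfect fields.

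The known proofs carry polynomial rings along through a reduction of bocses or ditalgebras, which requires a subalgebra complementary to the radical. We use instead Crawley-Boevey's reduction for lift categories~\cite{CB92,CB93}, written in terms of connections. It needs no splitting, but it handles only finitely many indecomposables at a time. The new point is that this suffices: when a tame bimodule algebra appears in a problem which is not wild, almost all of its tubes split off at once (Corollary~\ref{cor:split}). We pass between the tubes and the generic module by ultraproducts, a device familiar from the model theory of modules~\cite{Pr}. The use of Jordan blocks of staggered sizes in Lemma~\ref{lem:tube} is adapted from the critical case of Drozd's proof and from the wildness of the invariant subspace problem~\cite{RS06}.

Section~\ref{sec:basic} sets up matrix problems and their reductions. Section~\ref{sec:tops} collects the facts on hereditary algebras that we need and introduces a chain of submodules which detects splitting. Theorems~A and~B are proved in Section~\ref{sec:proofs}. Section~\ref{sec:appl} contains the proof of Theorem~C and returns to invariant subspaces.

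\section{Definitions and basic properties}\label{sec:basic}

Modules are right modules unless stated otherwise. We write $\ell$ for length over $O$, and $\ell_\Ga$ for length over a ring $\Ga$. Over an artin algebra flat modules are projective, products and ultraproducts of projectives are projective, and tensoring with a finitely generated module commutes with products and ultraproducts. A module of finite endolength is a direct sum of copies of finitely many indecomposables of finite endolength, and these have local endomorphism rings with nilpotent radical~\cite[\S4]{CB92}.

\subsection*{Matrix problems}
A \emph{problem} is a triple $\fA=(R,M,d)$. Here $R$ is an artin $O$-algebra with radical $J$, $M$ is a finitely generated $R$-bimodule on which $O$ acts centrally, and $d\colon R\to M$ is an $O$-linear derivation. An \emph{object} $X$ is a projective $R$-module $P_X$ with a \emph{connection}, that is, an additive map
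\[
\nabla_X\colon P_X\to P_X\otimes_RM,\qquad \nabla_X(pr)=\nabla_X(p)r+p\otimes dr.
\]
It is \emph{finite} if $P_X$ is finitely generated. An example is $(R,d)$.

For a bimodule $N$ put $N(X,Y)=\Hom_R(P_X,P_Y\otimes_RN)$. This is exact in $N$. For $f\in\Hom_R(P_X,P_Y)$ we write $f$ also for $f\otimes1$, and put
\[
\de f=\nabla_Yf-f\nabla_X\in M(X,Y).
\]
Then $\de(gf)=\de(g)f+g\,\de f$. The kernel and cokernel of $\de$ are denoted by $\Hom(X,Y)$ and $\Ext(X,Y)$. This defines an additive category $\Cc(\fA)$ with direct sums and split idempotents.

Every projective module carries a connection, and its connections form a torsor under $M(X,X)$. Hence, for a subbimodule $N$, every object of $\fA/N=(R,M/N,d)$ comes from an object of $\fA$. We call $f$ a \emph{morphism modulo $N$} if $\de f\in N(X,Y)$.

Put $\bar P=P/PJ$. A map $f$ of projectives is a split monomorphism, or a split epimorphism, if $\bar f$ is injective, or surjective, respectively. We call $f$ \emph{radical} if $\bar f=0$, and write $\Jj(X,Y)$ for the set of all radical maps $P_X\to P_Y$. If $M_1$ is a subbimodule containing $JM+MJ$, then $M_1+dJ$ is a subbimodule and
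\begin{equation}\label{eq:dJ}
M_1(X,Y)+\de\Jj(X,Y)=(M_1+dJ)(X,Y).
\end{equation}
Indeed, $\nabla_Y$ induces an $R$-linear surjection $P_YJ\to P_Y\otimes(M_1+dJ)/M_1$, and $\de f\equiv\nabla_Yf$ modulo $M_1$ for radical $f$. We put $M^\circ=JM+MJ+dJ$.

The \emph{height} of $X$ is $h(X)=\ell_\Ga(\bar P_X)$, where $\Ga=\End(X)$. For a finitely generated left $R$-module $C$, a composition series gives
\begin{equation}\label{eq:length}
\ell_\Ga(P_X\otimes_RC)\le h(X)\,\ell(C).
\end{equation}

\subsection*{Reduction}
Let $X$ be a finite object and $N\subseteq M$ a subbimodule. The \emph{reduction of $\fA$ at $X$ along $N$} is the problem
\[
\fA_X=(R_X,M_X,\de),\qquad R_X=\End_{\fA/N}(X),\quad M_X=N(X,X).
\]
For $X=(R,d)$ it is $(d^{-1}N,N,d)$. An object $Y$ of $\fA_X$ yields an object $\Psi Y$ of $\fA$ by
\[
P_{\Psi Y}=P_Y\otimes_{R_X}P_X,\qquad\nabla(q\otimes p)=\nabla_Y(q)(p)+q\otimes\nabla_X(p).
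\]
The Leibniz rule for $\nabla_Y$ says exactly that this is well defined. The next lemma is essentially Crawley-Boevey's.

\begin{lemma}\label{lem:red}
\begin{enumerate}
\item The functor $\Psi$ is fully faithful. Its essential image consists of the objects which modulo $N$ are direct summands of sums of copies of $X$. Moreover, $M_X(Y,Y')=N(\Psi Y,\Psi Y')$.
\item $\Psi$ preserves and reflects finiteness, and preserves finite height. If $\Psi f$ is radical, then so is $f$.
\item Let $X=\bigoplus X_s$, where the $X_s$ are indecomposable and pairwise non-isomorphic modulo $N$, and let $e_s\in R_X$ be the projections. Then $R_X$ is basic and
\[
h(\Psi Y)=\sum_s h_{\fA/N}(X_s)\,\ell_{\End(Y)}(\bar P_Ye_s).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $P_X$ is finitely generated, $-\otimes_{R_X}X$ is an equivalence from projective $R_X$-modules to the direct summands of sums of copies of $X$ in $\Cc(\fA/N)$. Adjunction gives $M_X(Y,Y')=N(\Psi Y,\Psi Y')$. Thus the connections on $P_Y$ correspond bijectively to the lifts to $\fA$ of the connection on $P_Y\otimes X$, and the maps $\de$ correspond.

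(2) Use \eqref{eq:length} for the height. If $f$ is not radical, then the identity of a non-zero projective $eR_X$ factors through $f$, so the identity of $eP_X\ne0$ factors through $\Psi f$. The assertion on finiteness also follows from $eP_X\neq0$.

(3) We have $\bar P_{\Psi Y}=P_Y\otimes\bar P_X$. The simple left $R_X$-module belonging to $e_s$ occurs $h_{\fA/N}(X_s)$ times in $\bar P_X$.
\end{proof}

We also write $\Psi$ for the functor attached to an iterated reduction. The problem $\fA$ counts as an iterated reduction of itself.

\subsection*{Duality}
An object of the opposite problem $\fA^\op$ is a projective left module $Q$ with a map $\nabla\colon Q\to M\otimes_RQ$ satisfying $\nabla(rq)=r\nabla q+dr\otimes q$. For a free $O$-module $F$, consider the object $(F\otimes_OR,1\otimes d)$ of $\fA$. We have
\[
M\otimes_R\Hom_R(P_X,F\otimes R)=\Hom_R(P_X,F\otimes M),
\]
so $X^F=(\Hom_R(P_X,F\otimes R),\de)$ is an object of $\fA^\op$. The ring $\End_O(F)$ acts on it by endomorphisms. Put $X^\vee=X^O$. For finite $X$, the map $\de\colon\Hom_R(P_X,P_Y)\to M(X,Y)$ becomes
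\begin{equation}\label{eq:dual}
P_Y\otimes P_{X^\vee}\to P_Y\otimes M\otimes P_{X^\vee},\qquad p\otimes q\mapsto\nabla p\otimes q+p\otimes\nabla q.
\end{equation}
By the symmetry of this formula, $X\mapsto X^\vee$ is a duality on finite objects which respects $\Ext$. The reduction of $\fA^\op$ at $X^\vee$ is opposite to that of $\fA$ at $X$.

\subsection*{Projective presentations}
Let $\fA_\La=(\La\times\La,\rad\La,0)$, where one factor acts on $\rad\La$ from the left and the other from the right. Its objects are the radical maps $\varphi\colon Q^1\to Q^0$ of projective $\La$-modules. The functor $\Coker\colon\Cc(\fA_\La)\to\Mod\La$ is full and dense. An object is a minimal presentation if and only if it has no non-zero direct summand with $Q^0=0$.

A morphism of minimal presentations which induces zero on cokernels is radical. The height of a minimal presentation and the endolength of its cokernel $Z$ bound each other up to a factor depending only on $\La$. This follows from \eqref{eq:length}, since $\bar Q^0$ is a quotient of $Z$, while $Z$ and $\bar Q^1$ are subquotients of $Q^0$.

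\section{Tops and tubes}\label{sec:tops}

If $N\supseteq M^\circ$ is a subbimodule, then $\bar\fA=(R/J,M/N,d)$ is a problem, called a \emph{top} of $\fA$. Each object $X$ induces an object $\bar X$ of $\bar\fA$, its top, and every object of $\bar\fA$ arises in this way. A map $f$ is a morphism modulo $N$ if and only if $\bar f$ is a morphism. Since $R/J$ is semisimple, the category $\Cc(\bar\fA)$ is abelian, and $\Ext$ is its $\Ext^1$.

We call a top \emph{rich} if it has infinitely many finite objects $S_0,S_1,\dots$ such that each $\End(S_a)$ is a division ring and
\[
\Hom(S_a,S_b)=0,\qquad\Ext(S_a,S_b)\ne0\qquad\text{for }a\ne b.
\]
A problem is \emph{wild} if some iterated reduction has a rich top.

\begin{lemma}\label{lem:inherit}
If $\fA$ is not wild, then neither are its reductions, its quotients $\fA/L$, nor $\fA^\op$.
\end{lemma}

\begin{proof}
This is clear for reductions, and follows for $\fA^\op$ by duality. Objects and subbimodules lift from $\fA/L$ to $\fA$. So a reduction of $\fA/L$ is a quotient of a reduction of $\fA$, and its tops are tops of that reduction.
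\end{proof}

\subsection*{Hereditary algebras}
We use the following results on representations of finite dimensional $k$-species without oriented cycles.
\begin{itemize}
\item[(H1)] A species of Dynkin type has finite representation type~\cite{DR}, so all its representations are direct sums of finite dimensional ones. If some component of a species is neither Dynkin nor Euclidean, then there is a full exact embedding of $\fmod K\langle x,y\rangle$ into its finite dimensional representations, for some field $K$; see~\cite{R76} and \cite[\S8]{CB92}.
\item[(H2)] A tame bimodule algebra $H$ has only finitely many indecomposable preprojective or preinjective modules of each endolength. The other finite dimensional indecomposables form infinitely many homogeneous tubes, with no morphisms or extensions between different tubes. A tube is a uniserial abelian category with one simple object $S$ and one indecomposable $S[a]$ of each length $a$. Its almost split sequences are $0\to S[a]\to S[a+1]\oplus S[a-1]\to S[a]\to0$. See~\cite{DR,R76,R79}.
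\item[(H3)] The algebra $H$ has a unique generic module $G$. A module $W$ is a direct sum of copies of $G$ if and only if $\Hom(S,W)=0=\Ext^1(S,W)$ for all simple regular $S$. Also $\Hom(G,S)=0=\Ext^1(G,S)$. The ring $\End(G)$ is a division ring, finite over its centre, which is a function field in one variable over $k$. See~\cite{R79,BGL,CBreg,CB92}.
\end{itemize}
The algebra $K\langle x,y\rangle$ has infinitely many finite dimensional simple modules, and any two have a non-split extension. So in the second case of (H1) the corresponding top is rich. By (H2), $S[a]$ has endolength at least $a$. Since $\Hom(S,-)$ and $\Ext^1(S,-)$ commute with ultraproducts, (H2) and (H3) also give:
\begin{itemize}
\item[(H4)] A non-principal ultraproduct of modules from pairwise distinct tubes is a direct sum of copies of $G$.
\end{itemize}

Assume now that $R$ is basic and that $N\supseteq M^\circ$ is a maximal subbimodule. Then $M/N=e'(M/N)e$ for primitive idempotents $e,e'$ of $R/J$. We speak of an \emph{edge} if $e\neq e'$, and of a \emph{loop} if $e=e'$.

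\begin{lemma}\label{lem:top}
Suppose that this top is not rich. Then $\Cc(\bar\fA)$ is the product of the category $\Hh$ of objects supported at $e,e'$ and the categories of vector spaces at the other vertices. For an edge, $\Hh=\Mod H$, where $H$ is of finite type or a tame bimodule algebra. For a loop,
\[
\Hh=\{W\in\Mod H\mid\Hom(S_\infty,W)=0=\Ext^1(S_\infty,W)\},
\]
where $H$ is a tame bimodule algebra and $S_\infty$ is simple regular.
\end{lemma}

\begin{proof}
Put $\bar M=M/N$. Adding $p\mapsto p\otimes m$ to all connections changes $d$ by an inner derivation and leaves $\de$ unchanged. So we may assume that $d$ vanishes on the idempotents of $R/J$. This gives the product decomposition. For an edge we then have $d=0$, and $\Hh$ consists of the linear maps $We\to We'\otimes\bar M$. These are the representations of a species with two vertices, and (H1) applies.

Consider a loop, with division ring $D$. We claim that $\Hh$ has infinitely many finite simple objects. Choose $0\ne m\in\bar M$. For irreducible $f\in k[t]$ let $Y_f=(k[t]/(f)\otimes_kD,\ 1\otimes d+t\otimes m)$. For a finite object $S$, the space $\Hom(S,Y_f)$ is the kernel of $1\otimes\de+t\otimes m_*$ on $k[t]/(f)\otimes\Hom_D(S,D)$. The map $m_*$ is injective; let $\sigma$ be a $k$-linear retraction. The kernel vanishes unless $f$ divides $\det(t+\sigma\de)$. Every $Y_f$ has a simple subobject, so the claim follows.

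If $\dim_D\bar M\geq2$, a dimension count shows $\Ext(S,S')\ne0$ for all non-zero finite $S,S'$ in $\Hh$, and the top is rich. So $\dim_D\bar M=1$. Let $E=D\oplus\bar M$, with the diagonal left action and the right action $(a,m)r=(ar,mr+a\,dr)$. The linear maps $W\to W'\otimes_DE$ are the modules over a tame bimodule algebra $H$. The category $\Hh$ consists of those for which the composite $W\to W'\otimes E\to W'$ is bijective. This composite is induced by a monomorphism between the two indecomposable projective $H$-modules. Its cokernel $S_\infty$ is indecomposable of dimension type $(1,1)$, hence simple regular.
\end{proof}

When $H$ is a tame bimodule algebra, we speak of a \emph{tame top}.

\subsection*{A chain of submodules}
For an object $X=(P,\nabla)$ of any problem, put $U_0=0$ and
\[
A_j=\{p\in PJ\mid p\otimes M\subseteq U_j\},\qquad U_{j+1}=U_j+\nabla(A_j).
\]
By the Leibniz rule these are $R$-submodules, and $\nabla$ induces an $R$-linear surjection $A_j\to U_{j+1}/U_j$. We have $U_j(X)\subseteq P\otimes M^\circ$.

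\begin{lemma}\label{lem:chain}
Let $N\supseteq M^\circ$, and let $L\subseteq M$ be a subbimodule with $LJ=0$.
\begin{enumerate}
\item $A_j$ and $U_j$ are preserved by morphisms modulo $L$. They commute with direct sums and ultraproducts.
\item If $U_j(X)=P_X\otimes N$, then $N(Y,X)=\de\Jj(Y,X)$ for all $Y$, and every morphism $\bar Y\to\bar X$ lifts to $\fA$.
\item If $U_j(X^F)=N\otimes P_{X^F}$ for all free $O$-modules $F$, then $N(X,Y)=\de\Jj(X,Y)$ for all $Y$, and every morphism $\bar X\to\bar Y$ lifts to $\fA$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $f$ is a morphism modulo $L$, then $\de f$ vanishes on $PJ$. The condition $p\otimes M\subseteq U_j$ can be tested on finitely many $O$-generators of $M$. Now use induction on $j$.

(2) Given $g\colon P_Y\to U_{i+1}$, projectivity yields $f\colon P_Y\to A_i$ with $g\equiv\nabla f$ modulo $U_i$. Then $g-\de f$ maps into $U_i$. This proves the equality by induction. A morphism $\bar Y\to\bar X$ comes from a map $f$ with $\de f\in N(Y,X)$, and we can correct $f$ by a radical map.

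(3) After adding a direct summand to $Y$, we may assume $P_Y=F\otimes R$. Then $\nabla_Y=1\otimes d+\sum c_s\otimes m_s$, a finite sum with $c_s\in\End_O(F)$ and $m_s\in M$. For $f\colon P_X\to P_Y$ we get
\[
\de f=\nabla_{X^F}(f)+\sum m_s\otimes c_sf.
\]
The $c_s$ preserve $A_i(X^F)$. So $\de f\equiv\nabla_{X^F}(f)$ modulo $U_i(X^F)$ for $f\in A_i(X^F)$. By induction $U_j(X^F)\subseteq\de\Jj(X,Y)$, and we conclude as in (2).
\end{proof}

\section{Proofs}\label{sec:proofs}

In the first two subsections $R$ is basic and $N$ defines a tame top. A simple subbimodule $L$ of $M$ satisfies $JL=LJ=0$, so that $P\otimes L=\bar P\otimes L$.

\subsection*{A criterion for wildness}

\begin{lemma}\label{lem:tube}
Let $L\subseteq N$ be a simple subbimodule, and fix a tube in $\Hh$ with simple object $S$. Assume that for objects of $\fA$ with tops in this tube, all morphisms between the tops lift to morphisms modulo $L$. Let $X$ have top $S[6]$, and put $U=\bigcup_jU_j(X)$. If $S\otimes L\not\subseteq U$, then $\fA$ is wild.
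\end{lemma}

\begin{proof}
\underline{Step 1:} \emph{Choice of connections.} Lift the inclusions $S[1]\subset\dots\subset S[6]$ to morphisms modulo $L$,
\[
X^{(1)}\to\dots\to X^{(6)}=X.
\]
Each of these maps $\iota$ is a split monomorphism of projectives. So $\de\iota=\mu\iota$ for some $\mu$ in $L(X^{(a+1)},X^{(a+1)})$. Subtracting $\mu$ from the connection of the target, successively for $a=1,\dots,5$, makes all these maps morphisms of $\fA$. By Lemma~\ref{lem:chain}(1) this does not change $U$.

\underline{Step 2:} \emph{A test object.} Let $I$ be the injective hull of $k$ over $O$, and $(-)^*=\Hom_O(-,I)$. We construct a finite object $Y$ and an $O$-linear map $\psi\colon M(Y,X)\to I$ such that
\begin{equation}\label{eq:psi}
\psi\circ\de=0,\qquad\psi(C)\ne0,\quad\text{where }C=\Hom_R(P_Y,S\otimes L).
\end{equation}
Write $X=(P,\nabla)$ and $W_0=\{w\in\bar P\mid w\otimes M/N=0\}$. Thus $W_0=0$ for a loop, and $W_0=\bar Pe$ for an edge. The map $\bar\nabla$ is injective on $W_0$, and $w\otimes M/N\subseteq\bar\nabla(W_0)$ implies $w\in W_0$. For a loop this is trivial. For an edge, a failure of either statement would give an injective submodule of the regular module $S[6]$. Put
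\[
A'=\{p\in P\mid p\otimes M\subseteq U\},\qquad U'=U+\nabla(A').
\]
The image of $A'$ in $\bar P$ lies in $W_0$. By the first statement, $p\in A'$ and $\nabla p\in P\otimes N$ imply $p\in PJ$, and then $\nabla p\in U$. Hence $U'\cap(P\otimes N)=U$. Together with the second statement this gives
\[
A'=\{p\in P\mid p\otimes M\subseteq U'\}.
\]

Let $Q\to((P\otimes M)/U')^*$ be a projective cover of left modules, and let $\langle-,-\rangle$ be the resulting pairing of $P\otimes M$ with $Q$. The $R$-linear map
\[
\beta\colon M\otimes Q\to(P/A')^*,\qquad\beta(m\otimes q)(p)=\langle p\otimes m,q\rangle,
\]
is surjective, because its dual is injective by the last description of $A'$. Choose a connection $\nabla_0$ on $Q$. Since $\nabla(A')\subseteq U'$, the formula
\[
\gamma(q)(p)=\langle\nabla p,q\rangle+\beta(\nabla_0q)(p)
\]
defines a map $\gamma\colon Q\to(P/A')^*$. It is $R$-linear by the two Leibniz rules. Write $\gamma=\beta\mu$, and let $Y$ be the object with $Y^\vee=(Q,\nabla_0-\mu)$. The pairing defines $\psi$ on $M(Y,X)=P\otimes M\otimes Q$. By \eqref{eq:dual} we have $\psi\de=0$. Finally $\psi(C)\neq0$, since $S\otimes L\not\subseteq U'$.

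\underline{Step 3:} \emph{Five Jordan blocks.} Choose $c>\ell(P_Y)$. For $u=1,\dots,5$ let $X_u$ have top $S[c+2u]$. Lift an epimorphism $S[c+2u]\to S[u+1]$ to a morphism $X_u\to X^{(u+1)}$ modulo $L$. It is a split epimorphism of projectives, so a change of the connection of $X_u$ by an element of $L(X_u,X_u)$ makes it a morphism. By composition we obtain morphisms $g_u\colon X_u\to X$. Put
\[
C_u=\Hom_R(P_Y,S[c+u]\otimes L),\qquad C'_u=\Hom_R(P_Y,S[c+u-1]\otimes L),
\]
both contained in $L(Y,X_u)$. Then $g_uC_u=C$ and $g_uC_u'=0$. Moreover:
\begin{equation}\label{eq:stair}
\text{a non-isomorphism }S[c+2v]\to S[c+2u]\text{ maps }S[c+v]\text{ into }S[c+u-1].
\end{equation}
For $v<u$ this follows by comparing lengths, and for $v=u$ from nilpotency. For $v>u$ it follows since $S[c+v]=\rad^vS[c+2v]$ in the tube.

\underline{Step 4:} \emph{Reduction to a star.} Reduce $\fA$ at $Y\oplus X_1\oplus\dots\oplus X_5$ along $L$. Let $e_0,\dots,e_5$ be the projections; they satisfy $\de e_u=0$. Now reduce at the free object of rank one along the subbimodule generated by $C_1,\dots,C_5$. Repeat this until ring and bimodule no longer decrease. We arrive at an iterated reduction $(B,M',\de)$ with
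\[
e_0,\dots,e_5\in B\subseteq\End_{\fA/L}(Y\oplus X_1\oplus\dots\oplus X_5),\qquad M'=\sum_uBC_uB.
\]
Modulo $L$, the $X_u$ are indecomposable and pairwise non-isomorphic, and none is a summand of $Y$. So $e_uBe_v\subseteq J'=\rad B$ whenever $u\ne v$. Put $B_0=e_0Be_0$. By \eqref{eq:stair} we have, for $u\geq1$,
\[
e_uM'e_0=C_u,\qquad e_uJ'M'e_0\subseteq C'_u,\qquad e_uM'J'e_0=C_u\rad B_0.
\]
The bimodule $\bar M'=M'/(M')^\circ$ is generated by the $C_u$, and the $e_u$ are central modulo $J'$. Hence $\bar M'$ is the direct sum of its blocks
\[
e_u\bar M'e_0=C_u/(K_u+C_u\rad B_0),\qquad K_u=e_uJ'M'e_0+\de(e_uBe_0),
\]
for $u=1,\dots,5$, and the induced derivation is zero.

The identity $\de(b)r=\de(br)-b\,\de r$ shows that $K_u$ is a right $B_0$-module. We have $\psi(g_uK_u)=0$, since $g_uC'_u=0$ and $g_u\de b=\de(g_ub)$. Let $K$ be the largest $B_0$-submodule of $C$ on which $\psi$ vanishes. By \eqref{eq:psi}, $C/K\ne0$. Each $C_u/K_u$ maps onto $C/K$, so all five blocks have a common simple $B_0$-quotient. Thus the top of $(B,M',\de)$ is given by a bipartite species in which one vertex has five neighbours. It is rich by (H1).
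\end{proof}

\begin{remark}
For $R=M=k[v]/(v^2)$ and $d=0$, the finite objects are square matrices over $R$. Take $L=N=vR$. The maps $\de f$, for radical $f$, cut $L(Y,X)$ down to $\Ext^1_{k[x]}(\bar Y,\bar X)$. For nilpotent tops, classifying the elements of this group is the invariant subspace problem.
\end{remark}

\subsection*{Almost all tubes split off}
Let $\Sigma$ be a finite set of tubes, containing that of $S_\infty$ in the case of a loop. We call an $H$-module \emph{ordinary}, with respect to $\Sigma$, if it is a direct sum of copies of $G$ and of modules from tubes outside $\Sigma$. An object is ordinary if its top is.

\begin{proposition}\label{prop:key}
If $\fA$ is not wild, then there are $\Sigma$ and $j$ such that $U_j(X)=P_X\otimes N$ for every ordinary object $X$.
\end{proposition}

\begin{proof}
We use induction on $\ell(N)$, the case $N=0$ being clear. Choose a simple subbimodule $L\subseteq N$. By Lemma~\ref{lem:inherit} the assertion holds for $\fA/L$, say with $\Sigma'$ and $j'$. It suffices to find $\Sigma\supseteq\Sigma'$ and $j$ with
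\begin{equation}\label{eq:goal}
P_X\otimes L\subseteq U_j(X)
\end{equation}
for all ordinary $X$. Indeed, $U_{j+i}(X)$ then contains the preimage of the $i$-th term of the chain for $\fA/L$, so that $U_{j+j'}(X)=P_X\otimes N$.

By Lemma~\ref{lem:chain}(2), morphisms into the top of a $\Sigma'$-ordinary object lift modulo $L$. In particular, such an object is determined modulo $L$ by its top. Let $X_G$ have top $G$, and let $\Ga=\End_{\fA/L}(X_G)$. Then $\Ga$ maps onto $\End(G)$, so $P_{X_G}\otimes M$ has finite length over $\Ga$. The $U_j(X_G)$ are $\Ga$-submodules. Fix $j$ with $U_j(X_G)=U_{j+1}(X_G)$.

This equality holds for every object whose top is a direct sum of copies of $G$. It therefore holds for all finite objects with top in a given tube, with the exception of finitely many tubes. Otherwise we could choose counterexamples in infinitely many distinct tubes, and their ultraproduct would contradict (H4) and Lemma~\ref{lem:chain}(1).

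Choose infinitely many of the remaining tubes outside $\Sigma'$. Let $S_\lambda$ be their simple objects, and let $X_\lambda$ have top $S_\lambda[6]$. The chain of $X_\lambda$ is stationary from $j$ on. Since $\fA$ is not wild, Lemma~\ref{lem:tube} gives $S_\lambda\otimes L\subseteq U_j(X_\lambda)$. Passing to a non-principal ultraproduct, we obtain
\[
S_\omega\otimes L\subseteq U_j(X_\omega),\qquad0\ne S_\omega\subseteq\bar X_\omega.
\]
By (H4), both $S_\omega$ and $\bar X_\omega$ are direct sums of copies of $G$. Some projection $\bar X_\omega\to G$ is non-zero on $S_\omega$. It maps $S_\omega$ onto $G$, since $\End(G)$ is a division ring. Lifting it modulo $L$ and applying Lemma~\ref{lem:chain}(1), we see that \eqref{eq:goal} holds for $X_G$.

The ultraproduct argument of the third paragraph now shows that \eqref{eq:goal} holds in all but finitely many tubes. It extends to all ordinary objects by taking direct sums.
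\end{proof}

\begin{corollary}\label{cor:split}
If $\fA$ is not wild, then $\Sigma$ can be chosen such that the following holds for every $X$ with indecomposable ordinary top and every object $Y$.
\begin{enumerate}
\item $N(Y,X)=\de\Jj(Y,X)$ and $N(X,Y)=\de\Jj(X,Y)$. All morphisms $\bar Y\to\bar X$ and $\bar X\to\bar Y$ lift to $\fA$.
\item If $\bar X$ is a direct summand of $\bar Y$, then $X$ is a direct summand of $Y$.
\item The idempotents $e,e'$ annihilate $N/M^\circ$ on both sides.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:key} to $\fA$ and to $\fA^\op$. Enlarge $\Sigma$ by the duals of the tubes excluded for $\fA^\op$. We claim that $X^F$ is ordinary for $\fA^\op$. If $X$ is finite, then the top of $X^F$ is a direct sum of copies of $\bar X^\vee$. Suppose $\bar X=G$, and let $W$ be the top of $X^F$. For simple regular $S\in\Hh$, formula \eqref{eq:dual} identifies $\Hom(S^\vee,W)$ and $\Ext(S^\vee,W)$ with $\Hom(G,F\otimes S)$ and $\Ext(G,F\otimes S)$. These vanish by (H3), since $F\otimes S$ is a summand of a product of copies of $S$. By (H3) and Lemma~\ref{lem:top}, $W$ is a direct sum of copies of the generic module. This proves the claim.

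Now (1) follows from Lemma~\ref{lem:chain}. For (2), lift the inclusion and the projection. For (3), take $Y=(R,d)$ in (1) and use \eqref{eq:dJ}.
\end{proof}

\subsection*{The reduction terminates}
A \emph{tame stage} of a problem $\fA$ which is not wild is an iterated reduction with basic ring, together with a tame top and a set $\Sigma$ as in Corollary~\ref{cor:split}.

\begin{proposition}\label{prop:tame}
Assume that $\fA$ is not wild, and let $h\geq0$. There are finitely many tame stages and a finite set $\Ee$ of finite indecomposable objects with the following property. Each object $Z$ of height at most $h$ either is a direct sum of copies of members of $\Ee$, or is isomorphic to $\Psi Z'$, where $Z'$ is an object of one of these stages and has an indecomposable ordinary direct summand.
\end{proposition}

\begin{proof}
A reduction along $M$ makes $R$ basic and does not increase heights. Choose subbimodules $M=M_0\supseteq\dots\supseteq M_t=0$ with $JM_i+M_iJ\subseteq M_{i+1}$. We use lexicographic induction on
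\[
\bigl(h,\ t,\ \ell(M/(M_1+dJ)),\ \ell(M/M_1)\bigr).
\]
The cases $h=0$ and $t=0$ are clear. If $M_1=M$, we shorten the filtration. Otherwise choose a maximal subbimodule $N\supseteq M_1$.

\emph{Case 1: $dJ\not\subseteq N$.} Then $N+dJ=M$. By \eqref{eq:dJ}, any two connections on a projective module are isomorphic modulo $N$, by a map $1+f$ with $f$ radical. Hence the reduction at $(R,d)$ along $N$ gives an equivalence. Its ring $R'=d^{-1}N$ satisfies $R'+J=R$. So $R'$ is basic with radical $J'=J\cap R'$, and heights are preserved. We use the filtration $N\supseteq M_1\supseteq\cdots$. Since $dJ'=dJ\cap N$, the third entry is unchanged. The fourth decreases.

\emph{Case 2: $dJ\subseteq N$.} Lemma~\ref{lem:top} applies. If the top is tame, we add it to our list of stages. By Corollary~\ref{cor:split}(2), it then remains to treat those $Z$ for which $\bar Z$ has no non-zero ordinary summand. The top $\bar Z$ has height at most $h$, so it is a direct sum of indecomposables of height at most $h$. By (H1)--(H3), these are finite and belong to a finite set independent of $Z$.

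Fix a subset $\Xx$ of this set, and consider those $Z$ for which precisely the members of $\Xx$ occur. Reduce along $N$ at the direct sum $X$ of lifts of these members. Then $Z\cong\Psi Z'$. If some member of $\Xx$ has height at least two, then $h(Z')<h$ by Lemma~\ref{lem:red}(3), and induction applies.

Assume that all members of $\Xx$ have height one. Each is then supported at a single vertex. It is one-dimensional unless this vertex carries the loop, in which case it is simple regular. Hence $\End(\bar X)$ is a product of division rings, and $\rad R_X=\Jj(X,X)$. So we may use the filtration $N(X,X)\supseteq M_1(X,X)\supseteq\cdots$, which has the same length $t$. By \eqref{eq:dJ} the new third entry is $\ell(N'(X,X))$, where $N'=N/(M_1+dJ)$. In the case of a loop, $N'$ vanishes at its vertex by Corollary~\ref{cor:split}(3). Every other vertex occurs at most once in $P_X$. Therefore
\[
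\ell(N'(X,X))\le\ell(N')<\ell(M/(M_1+dJ)),
\]
and induction applies again. There are only finitely many subsets $\Xx$, so the proof is complete.
\end{proof}

\subsection*{Pairs of matrices}
A family of objects in a top need not lift functorially. We get around this by using extensions from the last layer of a filtration in which they survive.

\begin{proposition}\label{prop:wild}
Let $\fB=(R,M,d)$ have a rich top. Then there are a finite object $X$, elements $\mu_1,\mu_2\in M(X,X)$ and a finite dimensional division $k$-algebra $\Delta$ such that the objects
\[
X_V=(V\otimes_OP_X,\ 1\otimes\nabla_X+x\otimes\mu_1+y\otimes\mu_2)
\]
have the following properties.
\begin{enumerate}
\item There are maps $\rho\colon\Hom(X_V,X_{V'})\to\Hom(\bar V,\bar V')\otimes_k\Delta$ which satisfy \textup{(W)} and vanish on radical morphisms.
\item If $\bar V$ has finite endolength, then $X_V$ has finite height.
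\item Each non-zero direct summand $X'$ of $X_V$ satisfies $M(X,X')\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a filtration $M=M_0\supseteq M_1\supseteq\dots\supseteq M_t=0$ with $JM_i+M_iJ\subseteq M_{i+1}$, where $M_1$ defines the rich top. Lift the objects $S_a$ to objects $X_a$. For each $a\geq1$ there is a largest $i$ with $M_i(X_a,X_0)\not\subseteq\im\de$. After renumbering, it has the same value $i$ for $a=1,\dots,5$. Choose $m_a\in M_i(X_a,X_0)\setminus\im\de$.

For $0\le a\le5$ let $\Ga_a=\End_{\fB/M_{i+1}}(X_a)$. Its image $\Delta_a$ in $\End(S_a)$ is a finite dimensional division algebra. Put $\Delta=\Delta_0$. By the choice of $i$, the group $\Ext(X_a,X_0)$, for $1\le a\le 5$, is the same for $\fB$ and for $\fB/M_{i+1}$. Thus the image $E_a$ of $M_i(X_a,X_0)$ in it is a $\Delta$-$\Delta_a$-bimodule, in which $m_a\ne0$.

For a pair $V$ put $F_0=V^2$ and $F_1=\dots=F_5=V$. Let $\iota_a\colon F_a\to F_0$ be the maps with components $(1,0)$, $(0,1)$, $(1,1)$, $(1,x)$, $(1,y)$. We define $X_V$ by adding $\sum_a\nu_a$, where $\nu_a=\iota_a\otimes m_a$, to the connection of $\bigoplus_{a=0}^5F_a\otimes X_a$. This object has the stated form.

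Write a map $\phi\colon P_{X_V}\to P_{X_{V'}}$ in blocks $\phi_{ba}\in\Hom_O(F_a,F'_b)\otimes\Hom_R(P_{X_a},P_{X_b})$. Note that the $O$-modules $\Hom_O(F_a,F'_b)$ are free. Let $\de$ refer to the direct sum connections. Then $\phi$ is a morphism if and only if, for all $a,b\geq1$,
\begin{gather*}
\de\phi_{b0}=0,\qquad\de\phi_{ba}=\phi_{b0}\nu_a,\qquad\de\phi_{00}=-\sum_{b\ge1}\nu'_b\phi_{b0},\\
\de\phi_{0a}=\phi_{00}\nu_a-\sum_{b\ge1}\nu'_b\phi_{ba}.
\end{gather*}
By the orthogonality of the $S_a$, the first equation makes $\phi_{b0}$ radical. The next two then show that $\phi_{ba}$ and $\phi_{00}$ are morphisms modulo $M_{i+1}$. So $\phi_{ba}$ is radical for $a\ne b$, and $\bar\phi_{aa}\in\Hom_k(\bar F_a,\bar F'_a)\otimes\Delta_a$ for $0\le a\le5$. The last equation gives
\begin{equation}\label{eq:five}
\bar\phi_{00}(\iota_a\otimes m_a)=(\iota'_a\otimes m_a)\bar\phi_{aa}\qquad\text{in }\Hom_k(\bar F_a,\bar F'_0)\otimes_kE_a.
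\end{equation}
Write $\bar\phi_{00}=\sum\alpha_s\otimes z_s$, where $(z_s)$ is a $k$-basis of $\Delta$. For each $a$ the elements $z_sm_a$ are linearly independent. By \eqref{eq:five}, each $\alpha_s$ therefore maps $\im\bar\iota_a$ into $\im\bar\iota'_a$. This means that $\alpha_s=\beta_s\oplus\beta_s$ with $\beta_s\in\Hom_{\kxy}(\bar V,\bar V')$. Put $\rho(\phi)=\sum\beta_s\otimes z_s$.

Since the $\phi_{b0}$ are radical, $\rho$ respects composition. If $\rho(\phi)=0$, then \eqref{eq:five} gives $\bar\phi_{aa}=0$ for all $a$. So a product of two such morphisms is radical, and the kernel is nilpotent.

Given $\beta\colon\bar V\to\bar V'$, choose an $O$-linear lift $\tilde\beta$. Put $\phi_{00}=(\tilde\beta\oplus\tilde\beta)\otimes1$ and $\phi_{aa}=\tilde\beta\otimes1$, and let all other $\phi_{ba}$ with $b\geq1$ be zero. The right-hand side of the last equation has coefficients in $\fm m_a\subseteq M_{i+1}(X_a,X_0)\subseteq\im\de$. So we can solve for $\phi_{0a}$, and obtain a morphism with $\rho(\phi)=\beta\otimes1$. This proves (1).

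The endomorphisms just constructed act through $\beta$ on $\bar F_0\otimes\bar P_{X_0}$ and on the quotient of $\bar P_{X_V}$ by this submodule. This proves (2).

A non-zero idempotent $\varepsilon$ of $X_V$ has $\rho(\varepsilon)\neq0$. Its image on $\bar F_0\otimes\bar P_{X_0}=(\bar F_0\otimes\Delta)\otimes_\Delta\bar P_{X_0}$ is then a non-zero sum of copies of $\bar P_{X_0}$. So $P_{X_0}$ is a summand of $P_{X'}$. Since $m_1\neq0$, this proves (3).
\end{proof}

\subsection*{Proof of Theorems~A and~B}
The following three steps show that each condition in Theorem~A is equivalent to the wildness of the problem $\fA_\La$. The first step then proves Theorem~B.

\underline{Step 1:} \emph{Assume that $\fA_\La$ is not wild.} Consider a tame stage and an object $X$ with indecomposable ordinary top. The bimodule of the stage is non-zero on $(X,X)$, so $\Psi X$ has $Q^0\ne0$ by Lemma~\ref{lem:red}(1). Being indecomposable, $\Psi X$ is a minimal presentation. By Lemma~\ref{lem:red}(2), the morphisms between such objects which are killed by $\Coker\Psi$ are radical. Hence $\Coker\Psi X\mapsto\bar X$ is a well-defined functor with nilpotent kernel. By Corollary~\ref{cor:split} it is full and the objects $X$ have finite height. So each tame stage gives a one-parameter family.

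Now apply Proposition~\ref{prop:tame} to the minimal presentations of the indecomposables of endolength at most $n$. With (H3) this gives the conclusions of Theorem~B. In particular $\La$ is generically tame. The endomorphism ring of a generic module is a nilpotent extension of some $\End(G)$, so $\La$ is not generically wild.

\underline{Step 2:} \emph{Assume that $\fA_\La$ is wild.} Apply Proposition~\ref{prop:wild} to an iterated reduction with a rich top. The presentation $\Psi X_V$ has the form $1\otimes\varphi_0+x\otimes\varphi_1+y\otimes\varphi_2$. It is minimal by part (3) and Lemma~\ref{lem:red}(1). As in Step~1, $\rho$ descends to the cokernels $T(V)$. So $\La$ is wild.

Let $\mathbb D$ be a division algebra which contains $\kxy$ and is generated by it. Choose a pair $V$ with $\bar V=\mathbb D$, where $x,y$ act by left multiplication. Then $\End(\bar V)=\mathbb D^\op$, and $T(V)$ has finite endolength by part (2). Modulo a nilpotent ideal, $\End T(V)$ lies between $\mathbb D^\op$ and $\mathbb D^\op\otimes\Delta$. So $T(V)$ is a finite direct sum of indecomposables $Z$, and $\mathbb D^\op$ embeds into a finite product of matrix rings over the rings $\End(Z)/\rad$. One of the latter is therefore not PI. The corresponding $Z$ has infinite length, so $\La$ is generically wild.

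\underline{Step 3:} \emph{A wild algebra is not generically tame.} For monic irreducible $f\in k[y]$ choose a monic lift $\tilde f\in O[y]$. Let $V_f$ be the localization of $O[x,y]/(\tilde f)$ at its nilradical. This is an $O$-free artinian ring of length $\ell(O)$, and $\bar V_f$ is the field $K_f=(k[y]/(f))(x)$. The ring $V_f$ acts on $T(V_f)$, so this module has endolength at most $\ell(O)\ell(Q^0)$.

Choose an indecomposable summand $Z_f$ of $T(V_f)$, with idempotent $\varepsilon$. Then $\rho(\varepsilon)\ne0$, and $\rho(\End Z_f)$ contains $K_f\rho(\varepsilon)$. This has infinite dimension over $k$, so $Z_f$ is generic. For $f\ne g$ we have $\Hom(\bar V_f,\bar V_g)=0$, hence $Z_f\not\cong Z_g$. Thus there are infinitely many generic modules of bounded endolength. \qed

\section{Applications}\label{sec:appl}

\subsection*{Almost split sequences}
Consider a tame stage and a tube outside $\Sigma$. Let $X_a$ be the object with top $S[a]$. Lift the two maps of the almost split sequence in (H2) to morphisms
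\[
g'\colon X_a\to X_{a+1}\oplus X_{a-1},\qquad g\colon X_{a+1}\oplus X_{a-1}\to X_a.
\]

\begin{lemma}\label{lem:ass}
For finite $Y$, every non-retraction $Y\to X_a$ factors through $g$, and every non-section $X_a\to Y$ factors through $g'$.
\end{lemma}

\begin{proof}
Let $f\colon Y\to X_a$ be a non-retraction. Then $\bar f$ is not a retraction, since a section would lift by Corollary~\ref{cor:split}. So $\bar f$ factors through $\bar g$. The map $g$ is a split epimorphism of projectives, and its kernel $K$ is an object with top $S[a]$. We can thus choose an $R$-linear map $u$ with $gu=f$ such that $\bar u$ is a morphism. Then $\de u\in N(Y,K)$. By Corollary~\ref{cor:split}(1), $\de u=\de u'$ for some $u'\colon P_Y\to P_K$. Now $u-u'$ is a morphism which lifts $f$. The second assertion is proved in the same way, using the cokernel of $g'$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
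Let $Z$ be non-projective of endolength at most $n$, with almost split sequence $0\to\tau Z\to E\to Z\to0$. If $Q^1\to Q^0$ is its minimal presentation, then $\tau Z\subseteq Q^1\otimes\La^*$. So the endolength of $\tau Z$ is bounded by \eqref{eq:length}. Every endomorphism of $Z$ or of $\tau Z$ extends to the sequence. Hence the endolength of $E$ is at most the sum of those of $Z$ and $\tau Z$.

Apply Proposition~\ref{prop:tame} to the minimal presentation of $\tau Z\oplus E\oplus Z$. For all but finitely many $Z$ it comes from a tame stage and has a summand $X_b$ as above. Put $Z_b=\Coker\Psi X_b$ for all $b$. These modules are indecomposable and pairwise non-isomorphic for $b\geq1$. There are epimorphisms $Z_{b+1}\to Z_b$, so their lengths increase strictly.

The functor $\Coker\Psi$ is full. By Lemma~\ref{lem:ass}, a module in its image which has an irreducible map to or from $Z_b$ is a summand of $Z_{b+1}\oplus Z_{b-1}$. It follows that $Z=Z_a$ for some $a$, and that $E$ is a summand of $Z_{a+1}\oplus Z_{a-1}$. Since $\ell(E)>\ell(Z)$, the summand $Z_{a+1}$ occurs. So $\tau Z$ is $Z_a$ or $Z_{a+2}$. But $\ell(\tau Z)=\ell(E)-\ell(Z_a)<\ell(Z_{a+1})$. Therefore $\tau Z\cong Z$.
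\end{proof}

\subsection*{Invariant subspaces and subgroups}
Let $A$ be a representation-finite artin $O$-algebra, and let $\vec Q$ be a finite acyclic quiver. The monomorphism category $\operatorname{mono}(\vec Q,A)$ consists of the representations of $\vec Q$ in $\fmod A$ for which, at each vertex, the sum of the incoming maps is injective. For $\vec Q=\mathbb A_2$ this is the invariant subspace problem when $A=k[T]/(T^n)$, and Birkhoff's problem when $A=\ZZ/p^n$.

Let $\overline{\fmod}\,A$ be the stable category modulo injectives. Gao, K\"ulshammer, Kvamme and Psaroudakis~\cite{GKKP} showed that the natural functor
\[
\operatorname{mono}(\vec Q,A)\longrightarrow\operatorname{rep}(\vec Q,\overline{\fmod}\,A)
\]
induces a bijection from the non-injective indecomposables onto the indecomposables of the target. Now $\overline{\fmod}\,A$ is the category of finitely generated projectives over an artin algebra $\Ga$. So the target is the category of finite objects of a problem $\mathfrak M$ with $d=0$. Its ring has one factor $\Ga$ for each vertex, and its bimodule has one summand $\Ga$ for each arrow.

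\begin{corollary}
If $\mathfrak M$ is wild, then $\operatorname{rep}(\vec Q,\overline{\fmod}\,A)$ contains objects $X_V$, indexed by the pairs of finite rank and given by matrices linear in $x,y$, such that $X_V\cong X_{V'}$ if and only if $\bar V\cong\bar V'$. Otherwise, for each $n$, all but finitely many indecomposables of $\operatorname{mono}(\vec Q,A)$ of endolength at most $n$ correspond to ordinary objects of finitely many tame stages. They are thus indexed by the regular modules of finitely many tame bimodule algebras.
\end{corollary}

\begin{proof}
Let $A'$ be an additive generator of $\fmod A$, generated by $r$ elements. For a representation $Z$, the projective $\Ga$-module at the vertex $i$ is a quotient of $\Hom_A(A',Z_i)\subseteq Z_i^r$. So the height of the image of $Z$ is at most $r$ times the endolength of $Z$. Now apply Propositions~\ref{prop:wild} and~\ref{prop:tame}.
\end{proof}

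\end{document}
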